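\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\AH}{AH}

\title{Lifting abelian actions on curves through power sums of Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for an action of a finite abelian $p$-group on a power series ring in characteristic $p$ to lift to characteristic zero. The condition is that the Artin--Schreier--Witt coefficients of the action define a point on one of finitely many explicit varieties over $\F_p$, built from power sums of Teichm\"uller representatives. For $(\Z/p)^2$ with $p$ odd and conductors $d_1\le d_2$, we deduce that the congruence $p\mid d_1$ of Green and Matignon is the only obstruction when $d_2\ge(p-1)d_1$, whereas a general action does not lift when $d_2\le(p-2)d_1$. The proof rests on the fact that principal units are controlled by Witt vectors and their Verschiebung, which allows Kummer theory to be carried over to characteristic $p$.
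\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $G$ a finite group. This paper is about the following property.

\begin{defn}
A \emph{local $G$-extension} is a $G$-Galois extension $k[[z]]/k[[t]]$. It \emph{lifts} if, for some finite extension $R$ of $W(k)$, the action of $G$ on $k[[z]]$ is the reduction of an action on $R[[z]]$ by $R$-algebra automorphisms.
\end{defn}

The local lifting problem asks which extensions lift. It governs the lifting of curves with automorphisms; see \cite{Ob2} for a survey. Cyclic extensions always lift \cite{SOS,GM,OW,Pop}. For groups with a cyclic Sylow $p$-subgroup, the answer conjectured by Obus \cite{Ob1} has recently been established \cite{KR}; for the dihedral case see also \cite{SO}.

For noncyclic abelian groups the problem has remained open. There are numerical obstructions \cite{GM,Ber,CGH}, and particular extensions are known to lift \cite{GM,Mat}. Pagot has treated $(\Z/2)^2$ and $(\Z/2)^3$ \cite{Pa2,Pa3}, and has shown that the numerical conditions do not suffice for $(\Z/p)^2$ with $p$ odd \cite{Pa1}; see also \cite{MPT}. The criteria of Green--Matignon \cite{GM} and Yang \cite{Ya} decide whether given characteristic zero lifts of the cyclic subextensions fit together.

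If an abelian group acts faithfully on $R[[z]]$ and has a nontrivial element of order prime to $p$, then it fixes the unique fixed point of that element and is cyclic. We may therefore assume that $G$ is an abelian group killed by $p^n$, which we write additively. Put $\hat G=\Hom(G,\Z/p^n)$ and $T=t^{-1}$, and write $\varphi$ for the Frobenius and $[x]$ for Teichm\"uller representatives in Witt rings. Our criterion involves the following data.

\begin{itemize}
\item The \emph{coefficients} of a local $G$-extension. Each $\chi\in\hat G$ is the character $\sigma\mapsto\sigma y-y$ of a unique equation
\begin{equation}\label{eq:standard}
\varphi(y)-y=\sum_{p\nmid q}w_q(\chi)[T]^q
\end{equation}
with $w_q(\chi)\in W_n(k)$ almost all zero. Set $c_0=0$, $c_q=qw_q$ for $p\nmid q$, and $c_{pq}=p\,\varphi(c_q)$. The conductor $d(\chi)$ is the least $d\ge0$ with $c_q(\chi)=0$ for all $q\ge d$. These facts go back to Schmid and Witt; see \cite{KW}.

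\item The \emph{admissible tuples}. For a tuple $g=(g_1,\dots,g_b)$ of nonzero elements of $G$, let $b(\chi)$ be the number of $j$ with $\chi(g_j)\ne0$. Call $g$ admissible if $b(\chi)=d(\chi)$ for all $\chi$. There are only finitely many admissible tuples, and the existence of one is Bertin's condition \cite{Ber}.

\item The \emph{varieties} $X(g)$. For variables $x_1,\dots,x_b,\varpi$, put
\begin{equation}\label{eq:gamma}
\mu=[1+\varpi]-1,\qquad \gamma_q(\chi)=\mu^{-1}\sum_{j=1}^b\chi(g_j)[x_j]^q\qquad(q\ge0).
\end{equation}
These are Witt vectors of length $n$, and $\mu$ is invertible where $\varpi\neq0$. Let
\[
X(g)\subset\A^b\times\A^1\times\prod_{\chi}W_n^{\,b(\chi)}
\]
be the Zariski closure of the graph of $(\gamma_q(\chi))_{\chi,\,0\le q<b(\chi)}$ over the locus $\varpi\ne0$. It is defined over $\F_p$.
\end{itemize}

\begin{thm}\label{thm:criterion}
Let $G$ be a finite abelian $p$-group. A local $G$-extension lifts if and only if there is an admissible tuple $g$ such that
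\[
\bigl(0,\,0,\,(c_q(\chi))_{\chi,\;0\le q<d(\chi)}\bigr)\in X(g).
\]
\end{thm}

Thus, for given conductors, the liftable extensions are cut out by polynomials in their coefficients, and these can be found by elimination over $\F_p$. In general the conductors alone do not decide liftability (Example~\ref{ex:plane}). For the smallest noncyclic group, however, they do in a large range.

\begin{thm}\label{thm:ranktwo}
Let $p$ be odd and $G=(\Z/p)^2$. Consider local $G$-extensions whose nontrivial characters have smallest conductor $d_1$ and largest conductor $d_2$.
\begin{enumerate}
\item If $p\nmid d_1$, none of them lifts.
\item If $p\mid d_1$ and $d_2\ge(p-1)d_1$, all of them lift.
\item If $d_2\le(p-2)d_1$, those that lift lie in a proper closed subset of the space of coefficients.
\end{enumerate}
\end{thm}

Part (1) is due to Green and Matignon \cite{GM}. As far as we know, no pair of conductors in odd characteristic was previously known for which all extensions lift. Part (3) shows that the factor $p-1$ in (2) cannot be lowered to $p-2$. We do not determine the exact threshold: for $(p-2)d_1<d_2<(p-1)d_1$ we have only the criterion of Theorem~\ref{thm:criterion}.

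\medskip
The proofs have a point of contact with an idea of Bauer \cite{Bau}. He shows that the points of a formal group with values in an algebra of characteristic $p$, the principal units in particular, do not depend on the full multiplication. They are governed by Witt vectors with their Frobenius and Verschiebung, for which a weaker ``$p$-polar'' structure is enough. In a similar spirit, we use Witt vectors to compare a $p$-adic field with its tilt. There is no homomorphism between the two fields, but their Witt vectors can be compared, and Kummer theory needs nothing more.

Let $C$ and $\K$ be the completed algebraic closures of $W(k)[1/p]$ and $k((\varpi))$. Tilting provides a multiplicative map $x\mapsto x^\sharp$ from $\K$ onto $C$. Let $K$ be the completion of $C(T)$ for the Gauss norm, with residue field $k(T)$ and absolute Galois group $\Gamma$. An element $f\in K^\times$ has a Kummer character $\kappa_f\colon\Gamma\to\mu_{p^n}$. A Witt vector $w\in W_n(k(T))$ has an Artin--Schreier--Witt character, which we view as an unramified character $\alpha_w\colon\Gamma\to\Z/p^n$. Call an element of $W_n(\K)$ \emph{integral} if it lies in $W_n(\OO_\K)$, and denote its reduction in $W_n(k)$ by a bar.

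\begin{thm}\label{thm:comparison}
There is a primitive $p^n$-th root of unity $\zeta\in C$ with the following property. For finitely many $x_j\in\m_\K$ and $m_j\in\Z$, put
\[
f=\prod_j(1-x_j^\sharp T)^{m_j},\qquad \gamma_q=\mu^{-1}\sum_jm_j[x_j]^q\in W_n(\K).
\]
Then $\kappa_f$ is unramified if and only if $\gamma_q$ is integral for all $q$ prime to $p$. In that case $\kappa_f=\zeta^{-\alpha_w}$ with $w=\sum_{p\nmid q}q^{-1}\bar\gamma_q[T]^q$.
\end{thm}

The computation behind this is modelled on the primary elements of Hasse and Vostokov \cite[Ch.~VI]{FV} and is related to Pulita's $\pi$-exponentials \cite{Pu}. The advantage of the present form is that power sums satisfy a linear recurrence. The infinitely many conditions in Theorem~\ref{thm:comparison} therefore reduce to as many as there are branch points.

\subsection*{Overview}
Section~\ref{sec:config} describes the points of $X(g)$ by configurations of labelled points over $\K$. In Section~\ref{sec:units} we express principal units through Witt vectors of the tilt, and in Section~\ref{sec:kummer} we prove Theorem~\ref{thm:comparison}. The proofs of Theorems~\ref{thm:criterion} and~\ref{thm:ranktwo} occupy Section~\ref{sec:proofs}.

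\section{Configurations and their power sums}\label{sec:config}

\begin{defn}
A \emph{configuration} is a finite family of points $x_j\in\OO_\K$, not necessarily distinct, with labels $g_j\in G\setminus\{0\}$. Its elements $\gamma_q(\chi)\in W_n(\K)$ are given by \eqref{eq:gamma}. It is \emph{centred} if all $x_j\in\m_\K$. It \emph{realizes} a local $G$-extension if it is centred, $g$ is admissible, and $\gamma_q(\chi)$ is integral with reduction $c_q(\chi)$ for all $\chi$ and all $q\geq0$.
\end{defn}

\begin{lemma}\label{lem:recurrence}
Fix a centred configuration and $\chi\in\hat G$, and write $\gamma_q=\gamma_q(\chi)$.
\begin{enumerate}
\item If $\gamma_q$ is integral for $q<b(\chi)$, then it is integral for all $q$, and $\bar\gamma_q=0$ for $q\ge b(\chi)$.
\item If $\gamma_q$ is integral, then so is $\gamma_{pq}$, and $\bar\gamma_{pq}=p\,\varphi(\bar\gamma_q)$.
\item The element $\gamma_0$ is integral if and only if $\chi(\sum g_j)=0$, and then $\gamma_0=0$.
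\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=b(\chi)$ and write $\prod_{\chi(g_j)\ne0}(X-[x_j])=X^d-\sum_{i<d}e_iX^i$. The $e_i$ are integral with reduction zero, and $\gamma_{q+d}=\sum_{i<d}e_i\gamma_{q+i}$ for all $q\ge0$. This proves (1).

We have $\mu\gamma_{pq}=\varphi(\mu\gamma_q)$, and $\varphi(\mu)/\mu=\sum_{i<p}[1+\varpi]^i$ reduces to $p$. This proves (2). Part (3) holds because $\mu\gamma_0=\chi(\sum g_j)$ lies in $\Z/p^n$ and $\bar\mu=0$.
\end{proof}

\begin{lemma}\label{lem:closure}
A $k$-point of the ambient space with $\varpi=0$ lies on $X(g)$ if and only if it is the reduction of $(x,\varpi,(\gamma_q(\chi)))$ for a configuration with labels $g$ such that $\gamma_q(\chi)$ is integral for $q<b(\chi)$. In particular, the condition of Theorem~\ref{thm:criterion} holds if and only if some configuration realizes the extension.
\end{lemma}

\begin{proof}
Such a configuration is an $\OO_\K$-point of the ambient space whose generic point lies on $X(g)$. Its special point then lies on $X(g)$ too.

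Conversely, choose an irreducible curve in $X(g)$ through the given point on which $\varpi$ is not identically zero. Normalizing and completing gives a $k[[s]]$-point whose generic point lies on the graph. Since $\varpi$ is a nonzero nonunit of $k[[s]]$, this ring is finite over $k[[\varpi]]$ and embeds over it into $\OO_\K$. The last assertion follows from Lemma~\ref{lem:recurrence}(1).
\end{proof}

\begin{remark}\label{rem:forms}
For $n=1$ we have $\mu=\varpi$, and the data are best written as differential forms:
\begin{align*}
\sum_q\gamma_q(\chi)\,t^{-q-1}dt&=\frac1\varpi\sum_j\chi(g_j)\frac{dt}{t-x_j},\\
\beta_\chi:=\sum_qc_q(\chi)\,t^{-q-1}dt&=-d\Bigl(\sum_qw_q(\chi)T^q\Bigr).
\end{align*}
Local $G$-extensions of $k[[t]]$ correspond to injective additive maps $\chi\mapsto\beta_\chi$ from $\hat G$ to the exact forms in $t^{-2}k[t^{-1}]\,dt$. The conductor $d(\chi)$ is the order of the pole of $\beta_\chi$.
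\end{remark}

\begin{example}\label{ex:cyclic}
After a change of the parameter $t$, any local $\Z/p$-extension is given by $y^p-y=T^m$ with $p\nmid m$. Take the $m$-th roots of $\varpi$ with label $1$, and the point $0$ with label $-m$. The resulting form $\varpi^{-1}d\log(1-\varpi T^m)$ reduces to $-d(T^m)$, so this configuration realizes the extension. Theorem~\ref{thm:criterion} thus recovers the lifting theorem of \cite{SOS} for $\Z/p$.
\end{example}

\begin{example}\label{ex:plane}
This example is Matignon's \cite{Mat}. Let $G\subset k$ be a two-dimensional $\F_p$-subspace, and let $r^{p^2-p-1}=\varpi$. Take the points $rv$ with labels $v$, for $0\ne v\in G$. Then $b(\chi)=p^2-p$ for all $\chi\ne0$.

For $q<p^2-p-1$, the sum of the $p$-adic digits of $q$ is less than $2p-3$. Hence $\chi(v)v^q$ is a polynomial function of degree less than $2(p-1)$ on $G$, and its sum over $G$ vanishes. For $q=p^2-p-1$ and $\chi\neq0$, the sum is nonzero by the Vandermonde determinant. So the configuration realizes an extension with $d_1=d_2=p^2-p$. For odd $p$, this extension lifts, but by Theorem~\ref{thm:ranktwo}(3) a general one with the same conductors does not.
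\end{example}

\section{Principal units and Witt vectors of the tilt}\label{sec:units}

Let $\Omega$ be the completion of an algebraic closure of $K$. We recall the standard facts on tilting \cite[\S3]{Sch}. The tilt $\Omega^\flat$ is a complete algebraically closed valued field of characteristic $p$. The map $\sharp\colon\Omega^\flat\to\Omega$ is multiplicative and surjective, preserves absolute values, and identifies the residue fields. On $A=W(\OO_{\Omega^\flat})$ there is a ring homomorphism
\[
\theta\colon A\to\OO_\Omega,\qquad \theta\Bigl(\sum p^j[x_j]\Bigr)=\sum p^jx_j^\sharp .
\]
All of this is $\Gamma$-equivariant, and the same holds with $C$ in place of $\Omega$.

Fix a compatible system $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$ of primitive roots of unity. Sending $\varpi$ to $\epsilon-1$ identifies $\K$ with $C^\flat$ \cite{Win}, and $|\varpi|=|\zeta_p-1|^p$. We use the letter $\mu$ also for $[\epsilon]-1\in A$, and we put
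\[
\xi=\mu/\varphi^{-1}(\mu)=\sum_{i<p}[\epsilon^{1/p}]^i,\qquad V(x)=\xi\,\varphi^{-1}(x).
\]
Then $\theta(\xi)=0$ and $\theta(\varphi^i\xi)=p$ for $i\ge1$. Moreover,
\begin{equation}\label{eq:Vmu}
V(\mu y)=\mu\,\varphi^{-1}(y).
\end{equation}

For $c\in\OO_{\Omega^\flat}$, the ideal $[c]A$ consists of the sums $\sum p^j[x_j]$ with all $|x_j|\le|c|$. Let $I$ be the union of these ideals over all $c$ with $|c|<1$. It is stable under $V$ and satisfies $I\cap p^iA=p^iI$. Its image in $A/p^n=W_n(\OO_{\Omega^\flat})$ consists of the Witt vectors with reduction zero.

The group $I$ will serve as the Witt vectors of $\m_\Omega$, with ghost components $\theta\circ\varphi^i$ and Verschiebung $V$. As in \cite{Bau}, we reach the principal units through the $p$-typical logarithm. Let $\AH(u)=\exp(\sum_iu^{p^i}/p^i)\in\Z_p[[u]]$ be the Artin--Hasse series. For $x\in I$, put
\[
E(x,u)=\exp\Bigl(\sum_{i\ge0}\theta(\varphi^ix)\frac{u^{p^i}}{p^i}\Bigr)\in\Omega[[u]].
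\]

\begin{lemma}\label{lem:exp}
If $x\in[c]A$, the coefficient of $u^m$ in $E(x,u)$ has absolute value at most $|c|^m$. The map $E(x)=E(x,1)$ is a $\Gamma$-equivariant homomorphism $I\to1+\m_\Omega$, and $E(Vx)=E(x)$.
\end{lemma}

\begin{proof}
The series $E(x,u)$ takes sums in $x$ to products, and $E([x_0],u)=\AH(x_0^\sharp u)$. This gives the bound for finite sums $\sum p^j[x_j]$. Each coefficient is a polynomial in finitely many $\theta(\varphi^ix)$, so the bound passes to infinite sums. The values of $\theta(\varphi^i\xi)$ show that $E(Vx,u)=E(x,u^p)$. By the bound, we may set $u=1$.
\end{proof}

Let $\NN$ be the group of sequences $a=(a_q)_{p\nmid q}$ with $a_q\in[\nu_q]W(\OO_\K)$ for some $\nu_q\in\m_\K$ tending to zero. If all terms of $a\in\NN$ are divisible by $p^i$, then $a\in p^i\NN$. Choose $T^\flat\in\Omega^\flat$ with $(T^\flat)^\sharp=T$, and define
\begin{equation}\label{eq:e}
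e(a)=\prod_{p\nmid q}E(a_q,T^q)=E\Bigl(\sum_{p\nmid q}a_q[T^\flat]^q\Bigr).
\end{equation}
The product and the sum converge, and they agree by the bound in Lemma~\ref{lem:exp}. The first expression shows that $e$ is a homomorphism $\NN\to1+\m_K$.

\begin{example}\label{ex:product}
The identity $1-X=\prod_{p\nmid q}\AH(X^q)^{-1/q}$ shows that the function $f$ of Theorem~\ref{thm:comparison} equals $e(a)$, where $a_q=-q^{-1}\sum_jm_j[x_j]^q$.
\end{example}

\section{Kummer and Artin--Schreier--Witt characters}\label{sec:kummer}

We need the following classical computation. Put $\lambda=\zeta_p-1$.

\begin{lemma}\label{lem:classical}
Let $f=1+\nu h$ with $\nu\in\m_C$ and $h\in\OO_K$. Suppose that $\bar h$ is a nonzero polynomial in $T$ all of whose exponents are prime to $p$.
\begin{enumerate}
\item If $|\nu|>|\lambda|^p$, then $f$ has no $p$-th root in an unramified extension of $K$.
\item If $|\nu|=|\lambda|^p$, then $f$ has no $p$-th root in $K$.
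\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $f=(1+\lambda v)^p$. If $|v|>1$, the term $(\lambda v)^p$ dominates in $f-1$. If $|v|\le1$, then $(f-1)/\lambda^p$ is integral and reduces to $\bar v^p-\bar v$.

In case (1) we must have $|v|>1$, so $\bar h$ becomes a $p$-th power in the residue field of $K(v)$. That residue field is therefore not separable over $k(T)$. In case (2) we must have $|v|\le1$. But $\bar v^p-\bar v$, with $\bar v\in k(T)$, cannot be a nonconstant polynomial of degree prime to $p$.
\end{proof}

For $a\in\NN$, write $w_q=\mu^{-1}a_q\in W_n(\K)$. These elements tend to zero as $q\to\infty$.

\begin{prop}\label{prop:unramified}
There is a primitive $p^n$-th root of unity $\zeta$ such that, whenever $a\in\NN$ and all $w_q$ are integral,
\[
\kappa_{e(a)}=\zeta^{\alpha_{\bar w}},\qquad\text{where }\bar w=\sum_q\bar w_q[T]^q .
\]
\end{prop}

\begin{proof}
Let $\hat\mu\in I\cap W(\OO_\K)$ be the sum of the first $n$ terms in the expansion $\mu=\sum p^j[\mu_j]$. By \eqref{eq:Vmu} we have $V\mu=\mu$, so $(1-V)\hat\mu=p^nh_0$ with $h_0\in I$. Put $\zeta=E(h_0)^{-1}$. Lemma~\ref{lem:exp} gives $\zeta^{p^n}=1$.

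Let $x=\sum a_q[T^\flat]^q\in I$ and $w=\sum w_q[T^\flat]^q\in W_n(\OO_{\Omega^\flat})$, so that $x\equiv\mu w\pmod{p^n}$. Both are fixed by the stabilizer $\Gamma_\infty\subset\Gamma$ of $T^\flat$. Since $\Omega^\flat$ is algebraically closed, there is a $y\in W_n(\OO_{\Omega^\flat})$ with
\[
y-\varphi^{-1}(y)=w .
\]
For $\sigma\in\Gamma_\infty$, the difference $\sigma y-y$ lies in $\Z/p^n$. Passing to the residue field shows that it equals $\alpha_{\bar w}(\sigma)$.

Choose $\hat y\in I$ with $\hat y\equiv\mu y\pmod{p^n}$. By \eqref{eq:Vmu},
\[
x-(1-V)\hat y=p^nh\quad\text{for some }h\in I .
\]
Hence $E(h)^{p^n}=E(x)=e(a)$. Let $\sigma\in\Gamma_\infty$, and let the integer $m$ represent $\alpha_{\bar w}(\sigma)$. Then $\sigma\hat y-\hat y=m\hat\mu+p^nh'$ with $h'\in I$. As $A$ has no $p$-torsion, it follows that
\[
\sigma h-h=-mh_0-(1-V)h' .
\]
Applying $E$ gives $\sigma E(h)/E(h)=\zeta^m$. So the asserted formula holds on $\Gamma_\infty$.

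The quotient of its two sides is thus a character of the Galois group of $K(T^{1/p^\infty})$ over $K$, and equals $\kappa_{T^i}$ for some $i$. Then $e(a)T^{-i}$ has a $p^n$-th root in an unramified extension. Since $e(a)$ reduces to $1$, the element $T^i$ is a $p^n$-th power in a separable extension of $k(T)$. Hence $p^n\mid i$, and the formula holds on $\Gamma$.

It remains to show that $\zeta$ is primitive. Take $a_1=\hat\mu$ and $a_q=0$ for $q>1$. If $\zeta^{p^{n-1}}=1$, the formula shows that $e(a)$ is a $p$-th power in $K$. But $\hat\mu\equiv[\varpi]\pmod p$, so $e(a)$ equals $\AH(\varpi^\sharp T)$ up to a $p$-th power. This contradicts Lemma~\ref{lem:classical}(2).
\end{proof}

\begin{prop}\label{prop:converse}
If $a\in\NN$ and $\kappa_{e(a)}$ is unramified, then all $w_q$ are integral.
\end{prop}

\begin{proof}
We show by induction on $i\le n$ that every $a_q$ lies in the ideal $(\mu,p^i)$ of $W(\OO_\K)$. There is nothing to prove for $i=0$. Suppose that the claim holds for $i-1$.

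The first $i-1$ components of each $w_q$ are then integral. Replace the remaining components by zero, multiply by $\mu$, and lift to $W(\OO_\K)$ by appending zeros. This gives $a'\in\NN$ to which Proposition~\ref{prop:unramified} applies, and $a=a'+p^{i-1}a''$ with $a''\in\NN$. The characters of $e(a)$ and $e(a')$ are unramified, hence so is that of $e(a'')^{p^{i-1}}$. Since $i\le n$ and $K$ contains all $p$-power roots of unity, $e(a'')$ has a $p$-th root in an unramified extension.

Let $\nu_q\in\m_\K$ be the class of $a''_q$ modulo $p$. Up to a $p$-th power, $e(a'')$ equals $\prod_q\AH(\nu_q^\sharp T^q)$. Unless all $\nu_q$ vanish, this product has the form considered in Lemma~\ref{lem:classical}, with $|\nu|=\max_q|\nu_q|$. Part (1) of that lemma gives $|\nu_q|\le|\lambda|^p=|\varpi|$ for all $q$. Thus $a''_q\in(\mu,p)$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
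Apply Propositions~\ref{prop:unramified} and~\ref{prop:converse} to the sequence of Example~\ref{ex:product}, for which $w_q=-\gamma_q/q$.
\end{proof}

\section{Good reduction and proof of the main theorems}\label{sec:proofs}

Given a local $G$-extension, the equations \eqref{eq:standard} define a connected $G$-cover $Y\to\PP^1_k$ branched only at $t=0$. By the local-global principle \cite{GM}, \cite[\S3]{Ob2}, the extension lifts if and only if this cover lifts to a $G$-cover of smooth projective curves over a finite extension of $W(k)$. The conductor-discriminant formula gives
\begin{equation}\label{eq:genus}
2\,\mathrm{genus}(Y)-2=-2|G|+\sum_{\chi}d(\chi).
\end{equation}
For a connected $G$-cover of $\PP^1$ in characteristic zero, the same formula holds with $d(\chi)$ replaced by the number of branch points of $\chi$.

In applying Kummer theory, we identify $\Z/p^n$ with $\mu_{p^n}$ by $1\mapsto\zeta^{-1}$, with $\zeta$ as in Theorem~\ref{thm:comparison}.

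\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:closure}, we must show that the extension lifts if and only if some configuration realizes it.

Suppose first that $(x_j,g_j)$ realizes it. Then $\sum g_j=0$ by Lemma~\ref{lem:recurrence}(3). Choose $a_j\in\m_C$, algebraic over $W(k)[1/p]$, with $a_j\equiv x_j^\sharp\pmod{p^{n+2}}$. Let $L$ be a finite extension of $W(k)[1/p]$ containing $\zeta$ and the $a_j$. The classes
\begin{equation}\label{eq:fchi}
f_\chi=\prod_j(1-a_jT)^{\chi(g_j)}\in L(T)^\times/(L(T)^\times)^{p^n}
\end{equation}
depend additively on $\chi$, and so define a $G$-cover of $\PP^1_L$. Since $\sum g_j=0$, the character $\chi$ is branched only at points $t=a_j$ with $\chi(g_j)\ne0$. It therefore has at most $d(\chi)$ branch points.

Elements of $1+p^{n+2}\OO_K$ are $p^n$-th powers, so over $K$ we may replace $a_j$ by $x_j^\sharp$ in \eqref{eq:fchi}. By Theorem~\ref{thm:comparison}, our cover induces over $K$ the unramified $G$-extension with residue field $k(Y)$. In particular, it is geometrically connected. The same description holds over the Gauss completion $K_L$ of $L(T)$ once $L$ is large enough. Indeed, $K$ is the completion of the henselian field $\bigcup_LK_L$, so $\Gamma$ is the intersection of the absolute Galois groups of the $K_L$.

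Let $\mathcal Y$ be the normalization of $\PP^1_{\OO_L}$ in the cover. Its special fibre is irreducible and generically reduced, with function field $k(Y)$. It is reduced because $\mathcal Y$ is normal. By flatness, its arithmetic genus equals the genus of the generic fibre, which is at most $\mathrm{genus}(Y)$ by \eqref{eq:genus} and the bound on branch points. A singular integral curve has larger arithmetic genus than its normalization. So the special fibre is $Y$, and $\mathcal Y$ is a lift.

Conversely, suppose that the cover lifts. The base of the lift is a projective line, and we choose a coordinate $t$ on it that reduces to the given one. Over $C$, the lift is described by a homomorphism $\chi\mapsto f_\chi$ from $\hat G$ to $C(T)^\times$ modulo $p^n$-th powers. Its branch points $a_j$ lie in $\m_C$, since $Y$ is unramified away from $t=0$. The order of $f_\chi$ at $a_j$ has the form $\chi(g_j)$ for some $g_j\neq0$. We have $\sum g_j=0$, and $f_\chi$ is given by the product in \eqref{eq:fchi}.

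Choose $x_j\in\m_\K$ with $x_j^\sharp=a_j$. The character of $f_\chi$ over $K$ is unramified and is the one defined by \eqref{eq:standard}. By Theorem~\ref{thm:comparison} and the uniqueness of \eqref{eq:standard}, the element $\gamma_q(\chi)$ is integral with reduction $c_q(\chi)$ for $p\nmid q$. Parts (2) and (3) of Lemma~\ref{lem:recurrence} extend this to all $q\ge0$. Part (1) then gives $d(\chi)\le b(\chi)$.

The two fibres of the lift have the same genus, so $\sum d(\chi)=\sum b(\chi)$ by \eqref{eq:genus}. Hence $g$ is admissible, and the configuration realizes the extension.
\end{proof}

Theorem~\ref{thm:criterion} holds for every choice of the parameter $t$. An extension that is realized with respect to one parameter is therefore realized with respect to all.

\medskip
From now on, $p$ is odd, $G=(\Z/p)^2$ and $n=1$, and we use the forms of Remark~\ref{rem:forms}. Choose a basis $\chi_1,\chi_2$ of $\hat G$ with conductors $d_1,d_2$. Write $\beta_i=\beta_{\chi_i}$, and write $g\in G$ as the pair $(\chi_1(g),\chi_2(g))$. All characters outside $\F_p\chi_1$ have conductor $d_2$.

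A nonzero element of $G$ is killed by exactly one of the $p+1$ lines in $\hat G$. The length $b$ of an admissible tuple therefore satisfies
\begin{equation}\label{eq:length}
pb=d_1+pd_2 .
\end{equation}

Part (2) of Theorem~\ref{thm:ranktwo} will be reduced to the following case.

\begin{prop}\label{prop:base}
Every local $G$-extension with $d_1=p$ and $d_2=p^2-p$ lifts.
\end{prop}

\begin{proof}
Choose $t$ so that $\chi_1$ is given by $y^p-y=T^{p-1}$. Then
\[
\beta_1=-t^{-p}dt,\qquad\beta_2=u\,t^{p-p^2}dt,
\]
where $u\in k[t]$, the form $u\,dt$ is exact, and $u_0=u(0)\ne0$. Write $\OO=\OO_\K$. Choose $\rho\in\m_\K$ such that $r=-\rho^{(p-1)^2}/u_0$ satisfies $r^{p-1}=\varpi$, and put $\delta=r/\rho$. Thus
\[
|\varpi|=|\rho|^{(p-1)^3},\qquad|\delta|=|\rho|^{p(p-2)} .
\]

We first deform $\beta_2$ to an exact form with $p$ poles of order $p-1$. Let
\[
P=t^pu-\rho^{p-1}u_0t,\qquad\eta=u^pP^{1-p}\,dt=(u/P)^p\,P\,dt .
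\]
The form $\eta$ is exact, because $u\,dt$ and $t\,dt$ are. By Weierstrass preparation, $P$ has $p$ roots in $\m_\K$. Let $\beta$ be the sum of the principal parts of $\eta$ at these roots. Weierstrass division shows that $\beta$, expanded in powers of $t^{-1}$, has coefficients in $\OO$ and reduces to $\beta_2$.

Substitute $t=\rho\tau$. Then $P=\rho^pU$ with $U=\tau^pu(\rho\tau)-u_0\tau$, and
\[
\varpi\eta=-\delta^{p-2}\eta',\qquad\eta'=u_0^{-1}u(\rho\tau)^p\,U^{1-p}\,d\tau .
\]
Since $U$ reduces to $u_0(\tau^p-\tau)$, it has a simple root $\tau_a\in\OO$ reducing to each $a\in\F_p$, with $\tau_0=0$. The $\rho\tau_a$ are the $p$ roots of $P$ found above.

Fix $a$ and put $s=\tau-\tau_a$. The form $\eta'$ is $s^{1-p}ds$ times a unit of $\OO[[s]]$, and it has no residue. Its principal part is therefore the differential of $s^{2-p}$ times a unit. Extracting a $(p-2)$-th root, we find $v_a\in s\,\OO[[s]]^\times$ such that this principal part equals $v_a^{1-p}dv_a$. For $a=0$ the principal part is $\tau^{1-p}d\tau$, and we take $v_0=\tau$.

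Next we replace each pole by $p-1$ simple poles. For $j\in\F_p^\times$, let $\tau_{a,j}$ be the point in the residue disc of $\tau_a$ at which $v_a=\delta j$. Then $v_a-\delta j$ is $\tau-\tau_{a,j}$ times a unit of $\OO[[s]]$. Modulo $\OO[[s]]\,ds$, we obtain
\[
\sum_j\frac{j\,d\tau}{\tau-\tau_{a,j}}\equiv\sum_j\frac{j\,dv_a}{v_a-\delta j}=\frac{-\delta^{p-2}\,dv_a}{v_a^{p-1}-\delta^{p-1}} .
\]
Expand in the ring of series $\sum_{i\in\Z}b_is^i$ with $b_i\in\OO$ and $b_i\to0$ as $i\to-\infty$. The right hand side is congruent to $-\delta^{p-2}v_a^{1-p}dv_a$ modulo $\delta^{2p-3}$. Compare the terms with negative exponents, re-expand them in powers of $t^{-1}$, and sum over $a$. The re-expansion preserves congruences, because $s^{-i}ds=\rho^{i-1}(t-\rho\tau_a)^{-i}dt$. The result is
\begin{equation}\label{eq:approx}
\sum_{a,j}\frac{j\,dt}{t-\rho\tau_{a,j}}\equiv\varpi\beta\pmod{\delta^{2p-3}} .
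\end{equation}
For $p\ge3$ we have $p(p-2)(2p-3)>(p-1)^3$, so $|\delta^{2p-3}|<|\varpi|$.

Now consider the configuration consisting of
\begin{itemize}
\item the points $rj$ with labels $(1,j)$, for $j\in\F_p$;
\item the points $\rho\tau_{a,j}$ with labels $(0,j)$, for $a,j\in\F_p^\times$.
\end{itemize}
The character $\chi_1$ is nonzero on $p$ labels. Each $\chi_2+c\chi_1$ is nonzero on $(p-1)+(p-1)^2=p^2-p$ labels. So the tuple of labels is admissible.

The form belonging to $\chi_1$ is
\[
\frac1\varpi\sum_{j\in\F_p}\frac{dt}{t-rj}=\frac{-dt}{t^p-\varpi t},
\]
which reduces to $\beta_1$. Since $\rho\tau_{0,j}=rj$, the form belonging to $\chi_2$ is $\varpi^{-1}$ times the left hand side of \eqref{eq:approx}. It is integral and reduces to $\beta_2$. By additivity in $\chi$, the configuration realizes the extension, and Theorem~\ref{thm:criterion} applies.
\end{proof}

The passage to larger conductors follows Pop's method \cite{Pop} of splitting a branch point within characteristic $p$.

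\begin{proof}[Proof of Theorem~\ref{thm:ranktwo}]
Part (1) follows from \eqref{eq:length}. So assume $d_1=lp$.

For (2), write $d_2=l(p^2-p)+h$ with $h\ge0$, and $\beta_i=u_it^{-d_i}dt$ with $u_i\in k[t]$ and $u_i(0)\ne0$. For $a=(a_1,\dots,a_l)\in k^l$, put $Q=\prod_i(t-a_i)$ and
\[
\beta_1^a=\frac{u_1\,dt}{Q^p},\qquad\beta_2^a=\frac{u_2\,dt}{t^hQ^{p^2-p}} .
\]
These forms are exact, since they differ from $\beta_1$ and $\beta_2$ by factors that are $p$-th powers. Each of them is the sum of its principal parts.

Suppose that the $a_i$ are distinct and are not roots of $tu_1u_2$. The principal parts at $a_i$ then define a local $G$-extension with conductors $p$ and $p^2-p$. By Proposition~\ref{prop:base}, Theorem~\ref{thm:criterion} and \eqref{eq:length}, it is realized, in the parameter $t-a_i$, by a configuration of $p^2-p+1$ points. If $h>0$, the principal part of $\beta_2^a$ at $0$ defines a $\Z/p$-extension of conductor $h$. By Example~\ref{ex:cyclic} it is realized by $h$ points, whose labels we place in $0\times\Z/p$.

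Translate these configurations to their respective centres and take the union. Its tuple of labels $g$ is admissible for the original extension. Its forms for $\chi_1$ and $\chi_2$ are integral and reduce to $\beta_1^a$ and $\beta_2^a$. By Lemma~\ref{lem:closure}, the variety $X(g)$ contains the point
\[
z(a)=\bigl(x(a),0,\gamma(a)\bigr).
\]
Here $x(a)$ lists each $a_i$ exactly $p^2-p+1$ times and $0$ exactly $h$ times. The entry $\gamma(a)$ lists the relevant coefficients, in powers of $t^{-1}$, of the $\F_p$-linear combinations of $\beta_1^a$ and $\beta_2^a$.

The point $z(a)$ depends polynomially on $a$. The union of the finitely many $X(g)$ with $g$ admissible is closed, and it contains $z(a)$ for all $a$ in a dense open set. It therefore contains $z(0)$. By Theorem~\ref{thm:criterion}, the extension lifts.

For (3), let $g$ be admissible, so that $b=d_2+l$. The variety $X(g)$ is irreducible of dimension $b+1$, and its subset $\varpi=0$ has dimension at most $b$. The additive group acts on this subset through the substitutions
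\[
x_j\mapsto x_j+a,\qquad\gamma_q\mapsto\sum_i\binom qi a^{q-i}\gamma_i .
\]
The translates of the fibre over $x=0$ are pairwise disjoint, so that fibre has dimension at most $b-1$. By Theorem~\ref{thm:criterion}, the liftable pairs $(\beta_1,\beta_2)$ lie in a closed set of dimension at most $b-1$.

On the other hand, the pairs with the given conductors, if there are any, form a dense open subset of an affine space of dimension
\[
l(p-1)+d_2-1-\Bigl\lfloor\frac{d_2-1}p\Bigr\rfloor .
\]
If $d_2\le(p-2)d_1$, the last term is at most $l(p-2)-1$. The dimension is then at least $d_2+l=b$, which proves (3).
\end{proof}

\end{document}
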